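\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SLE}{SLE}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LN}{\mathcal{N}}
\newcommand{\ud}{\mathrm{d}}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}
\title{Loop-Erased Random Walk Cycles and SLE Loops on the Torus:\\ the Exact Law of the Modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A non-contractible simple loop cuts a flat torus into an annulus. We find the law of the modulus of this annulus under the $\SLE_\kappa$ loop measure, for every $\kappa\in(0,4)$, every torus and every homotopy class. For $\kappa=2$, this is the limiting law for the cycle of a uniform cycle-rooted spanning tree. For $\kappa=8/3$, it gives a closed formula for the mass of Werner's self-avoiding loop measure in each homotopy class. For every $\kappa$, it shows that sewing Cardy's annulus partition function along an SLE loop produces the non-contractible part of the torus formula predicted by Di Francesco, Saleur and Zuber in 1987. The proof counts, with signs, the closed flow lines of a Gaussian free field with real monodromy.
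\end{abstract}

\section{Introduction}

We determine the law of the conformal modulus of a flat torus cut along an SLE loop. The question arises from the uniform spanning tree (UST). Liu and Wu~\cite{LW} describe the loop-erased random walk (LERW) branch joining two wired sides of a polygon. Their answer is expressed through a conformal map onto a slit rectangle, whose height is fixed by the polygon. A torus has no sides. There the branch closes up into a cycle, and this cycle is the wired boundary for the rest of the tree. The rectangle becomes a cylinder, and its height is a random variable produced by the branch. We compute its law for LERW, and for all $\SLE_\kappa$ loops with $\kappa\in(0,4)$.

Fix $\tau$ with $y:=\Im\tau>0$ and let $\T_\tau=\C/(\Z+\tau\Z)$. We consider simple loops $\gamma$ in $\T_\tau$ that are homotopic to $[0,1]$; any other non-trivial class is reduced to this one by a change of basis of the lattice. The \emph{modulus} $M=M(\gamma)$ is the number such that $\T_\tau\setminus\gamma$ is conformally equivalent to the cylinder of circumference $1$ and height $M$. The statement involves a measure and three special functions.

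We begin with the measure. Set
\[
\chi=\frac{2}{\sqrt\kappa}-\frac{\sqrt\kappa}{2},\qquad c=1-6\chi^2 .
\]
Let $\Lambda_D(K,K')$ be the Brownian loop measure of the oriented loops in $D$ that meet both $K$ and $K'$.

\begin{lemma}[Existence: \cite{Wer,KW,BD,Zhan}. Uniqueness: \cite{Wer} for $c=0$, \cite{BJ} in general]\label{lem::MKS}
Up to a multiplicative constant, there is exactly one non-zero family of measures $\nu_D$ on simple loops in bounded planar domains $D$ with the following properties. It is conformally invariant. It gives finite mass to the loops that go around an annulus compactly contained in $D$. For $D'\subset D$,
\begin{equation}\label{eqn::restriction}
\nu_{D'}(\ud\gamma)=\mathbf 1_{\{\gamma\subset D'\}}\exp\Big(\frac c2\Lambda_D(\gamma,D\setminus D')\Big)\,\nu_D(\ud\gamma).
\end{equation}
\end{lemma}

This is the $\SLE_\kappa$ loop measure, whose existence and uniqueness were conjectured in~\cite{KS}. On the torus the Brownian loop mass is infinite, so we renormalize it. With $t(\ell)$ the duration of a loop, let
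\[
\Lambda_{\T_\tau}(K,K')=\lim_{\epsilon\to0}\Big(\int\mathbf 1_{\{\ell\text{ meets }K\text{ and }K'\}}\,e^{-\epsilon t(\ell)}\,\mu^{\mathrm{loop}}(\ud\ell)+\log(\epsilon y)\Big).
\]
We define $\nu_\tau$, on loops homotopic to $[0,1]$, by requiring~\eqref{eqn::restriction} for $D=\T_\tau$ and all annuli $D'$ in that class. The renormalization only affects a multiplicative constant, and plays no role when $c=0$.

Next come the special functions. Let $\eta$ be the Dedekind function, and set
\[
d(M)=2M\,\eta(2iM)^2=\eta\big(i/(2M)\big)^2,\qquad d_\tau=y\,|\eta(\tau)|^4 .
\]
Here $d(M)$ is the determinant of the Dirichlet Laplacian of the cylinder, and $d_\tau$ is the determinant of the Laplacian of the torus, without the zero mode and divided by the area. Let $\rho_\kappa$ be the probability density on $(0,\infty)$ given by
\begin{equation}\label{eqn::rho}
\rho_\kappa(t)=\frac{8\pi}{\kappa}\sum_{k\ge1}(-1)^{k+1}k^2e^{-4\pi k^2t/\kappa},\qquad
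\int_0^\infty e^{-st}\rho_\kappa(t)\,\ud t=\frac{\sqrt{\pi\kappa s}/2}{\sinh(\sqrt{\pi\kappa s}/2)} .
\end{equation}

\begin{theorem}\label{thm::main}
Fix $\kappa\in(0,4)$. There is a constant $C_\kappa\in(0,\infty)$ such that, for every $\tau$,
\begin{equation}\label{eqn::main}
\nu_\tau[M\in\ud m]=C_\kappa\,\frac{y^{3/2}}{m^{1/2}}\left(\frac{d(m)}{d_\tau}\right)^{(1-c)/2}\rho_\kappa(y-m)\,\mathbf 1_{\{0<m<y\}}\,\ud m .
\end{equation}
In particular, $\nu_\tau$ is finite, and the normalized law of $M$ does not depend on $\Re\tau$.
\end{theorem}

The case $\kappa=2$ answers the question about LERW.

\begin{corollary}\label{cor::lerw}
Let $1/\delta$ be an integer and let $\tau_\delta\in\delta\Z^2$ tend to $\tau$ as $\delta\to0$. Choose uniformly a connected spanning subgraph of $\delta\Z^2/(\Z+\tau_\delta\Z)$ with exactly one cycle, this cycle being homotopic to $[0,1]$. The modulus of the cycle converges in law, and the limit has density proportional to $m\,\eta(2im)^3\rho_2(y-m)$ on $(0,y)$.
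\end{corollary}

For general $\kappa$, the theorem connects two formulas from the physics of loop models. Let $g=4/\kappa$, let $T_k$ and $U_k$ be the Chebyshev polynomials, with $U_{-k-1}=-U_{k-1}$, and set
\[
Z_n^{\mathrm{ann}}(M)=\frac1{\sqrt{d(M)}}\sum_{k\in\Z}U_{k-1}\Big(\frac n2\Big)e^{-\frac{\pi g(k-1/g)^2}{4M}},\qquad
Z_n^{\mathrm{tor}}(\tau)=\frac1{\sqrt{d_\tau}}\sum_{k\ge1}2T_k\Big(\frac n2\Big)e^{-\frac{\pi gk^2}{4y}} .
\]
The first is Cardy's annulus partition function~\cite{Cardy}, with weight $n$ for each non-contractible loop. The second is, up to a constant factor, the part of the torus partition function of Di Francesco, Saleur and Zuber~\cite{DSZ} that belongs to the class of $[0,1]$. Applying $\partial_n$ to it marks one non-contractible loop.

\begin{corollary}\label{cor::sewing}
For $\kappa\in(0,4)$ there is $C'_\kappa\in(0,\infty)$ such that, for all $\tau$ and $n$,
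\begin{equation}\label{eqn::sewing}
\int\left(\frac{d(M)}{d_\tau}\right)^{c/2}Z_n^{\mathrm{ann}}(M)\,\ud\nu_\tau=C'_\kappa\,\partial_nZ_n^{\mathrm{tor}}(\tau).
\end{equation}
For $\kappa=8/3$, the mass of Werner's self-avoiding loop measure in the class of $[0,1]$ is a constant times
\begin{equation}\label{eqn::saw}
\frac{y\,\eta(2iy/3)^3}{|\eta(\tau)|^2}.
\end{equation}
\end{corollary}

The proof evaluates one quantity in two ways. We take a Gaussian free field (GFF) on $\T_\tau$ that increases by a real number $v$ along $\tau$, and look at its closed flow lines at a fixed level.
\begin{itemize}
\item In Section~\ref{sec::count}, we show that the number of these loops, counted with signs according to their orientation, equals $1$. This is a topological argument.
\item In Section~\ref{sec::intensity}, we show that their intensity is $\nu_\tau$ times a Gaussian weight in $v/\sqrt M$. Since $v$ can be varied, the signed count determines the Laplace transform of $1/M$.
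\end{itemize}
It is essential that $v$ is a continuous parameter. For $\kappa=2$, the dimer model associated with the UST only realizes the values $v\in2\pi\chi\Z$, and these do not suffice to invert a Laplace transform.

\medbreak
The closest earlier results, and the ideas we borrow, are the following. To our knowledge, the law of the modulus on a torus was not known for any $\kappa$.
\begin{itemize}
\item Kenyon~\cite{Ken} computed the limiting law of the number and homology class of the cycles of cycle-rooted spanning forests on the square torus. The cycles themselves converge by~\cite{KK,BLR}, and Benoist and Dub\'edat~\cite{BD} built the $\SLE_2$ loop measure from the UST. Our signed count is a continuum version of the relation between oriented cycles and the height change of dimers, see~\cite{DG}.
\item Ang, Remy and Sun~\cite{ARS} computed laws of moduli in annuli and proved Cardy's formula for the self-avoiding loop. Ang, Cai, Sun and Wu~\cite{ACSW} found the law of the electrical thickness of the SLE loop on the sphere. See~\cite{JSW} for recent work in the disk. The methods of~\cite{ARS,ACSW} rest on Liouville quantum gravity, which we do not use.
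\item Aru, Lupu and Sep\'ulveda~\cite{ALS} obtained extremal distances of level loops of the GFF, and the idea of reading a modulus from a change of boundary values appears there.
\item The matching of GFF partition functions with the restriction property of SLE is due to Dub\'edat~\cite{Dub}. The theory of flow lines is due to Miller and Sheffield~\cite{MS1,MS4}.
\end{itemize}

\section{SLE loop on the torus: the signed count}\label{sec::count}

Set $\lambda=\pi/\sqrt\kappa$ and $\lambda'=\lambda-\pi\chi/2=\pi\sqrt\kappa/4$. Our GFF has covariance asymptotic to $-\log|z-z'|$ on the diagonal. Let $h_\tau$ be the GFF on $\T_\tau$ with spatial average zero, viewed as a doubly periodic field on $\C$. For $v,a\in\R$, define
\begin{equation}\label{eqn::field}
h(z)=h_\tau(z)+\frac{v}{y}\Im z+a,\qquad\text{so that}\quad h(z+1)=h(z),\quad h(z+\tau)=h(z)+v .
\end{equation}
This is a field on the cylinder $X=\C/\Z$. In Section~\ref{subsec::pre} we define two sets $\LL_+(h)$ and $\LL_-(h)$ of non-contractible simple loops in $X$. They consist of the closed flow lines at level $0$ that run leftwards and rightwards, respectively. This section proves the following statement.

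\begin{proposition}\label{prop::count}
Suppose that $v\in2\pi\chi\Q$ and $v\ge2\lambda$, and let $a$ be uniform in $[0,v)$. Then $\E[\#\LL_\pm]<\infty$, and almost surely
\[
\#\LL_+-\#\LL_-=1 .
\]
Moreover, every $\gamma\in\LL_\pm$ projects to a simple loop in $\T_\tau$.
\end{proposition}

\subsection{Preliminaries}\label{subsec::pre}

We first need a substitute for the tangent direction of a rough curve. Let $\xi$ be a path that is injective near each time. A \emph{framing} of $\xi$ is a continuous branch $\alpha(s,t)$ of $\arg(\xi(t)-\xi(s))$, defined for $s<t$ close to each other. Two framings differ by a constant in $2\pi\Z$. On a simple path, a framing extends uniquely to all $s<t$. A conformal map $w$, together with a branch of $\log w'$, transports framings: one adds $\Im\log\frac{w(x)-w(x')}{x-x'}$. We use two elementary facts.
\begin{itemize}
\item Along a Jordan curve, the framing changes by $2\pi$ after a counterclockwise turn and by $-2\pi$ after a clockwise turn. This is Hopf's Umlaufsatz.
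\item Suppose that $\xi$ is simple and $\xi(t+T)=\xi(t)+\omega$ with $\omega\ne0$. Then $\alpha(t,t+T)$ is a continuous determination of $\arg\omega$, hence a constant $\phi$, and so the framing is periodic. The chords issued from a point where $\xi$ is farthest to one side stay in a half-plane. Therefore $\alpha(s,t)\to\phi$ as $t\to\infty$. We call $\phi$ the \emph{direction} of the framed path.
\end{itemize}

Let $\beta$ be a framed simple arc. Map a one-sided neighborhood of $\beta$ conformally onto a half-disc by $w$, so that $\beta$ becomes a real segment run from left to right. Choose the branch of $\log w'$ for which the new framing is $0$. A harmonic function $f$ has \emph{flow line boundary values of angle $\theta$} if, as one approaches $\beta$,
\[
f+\chi\arg w'\ \longrightarrow\ -\chi\theta-\lambda'\ \text{ on the left side},\qquad f+\chi\arg w'\ \longrightarrow\ -\chi\theta+\lambda'\ \text{ on the right side}.
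\]

We now recall the facts we need about flow lines of the whole-plane GFF. They come from~\cite[Section~1.2]{MS4} and are restated here in terms of framings. We shift the field by $\pi\chi/2$, so that a flow line of angle $\theta$ formally points in the direction $h/\chi+\theta$. Angles are taken in $\pi\Q$, and starting points in a countable dense set invariant under $\Z+\tau\Z$. An \emph{arc} means a non-trivial sub-path of one of these flow lines.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The flow line $\xi_z^\theta$ is a continuous path from $z$ that depends only on $\theta$ modulo $2\pi$. It leaves every bounded set and, after time $0$, almost surely avoids any given point. Its lift to the universal cover of $\C\setminus\{z\}$ is simple. Up to its exit from an open set, it is determined by the field in that set. It carries a framing, determined by the field near any of its arcs. At stopping times it is a local set, whose harmonic function has flow line boundary values of angle $\theta$. If $w$ is conformal and $h=\tilde h\circ w-\chi\arg w'$, then $w$ maps framed flow lines of $h$ to framed flow lines of $\tilde h$.

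\item\label{F2} Let $\beta_1,\beta_2$ be simple arcs with angles $\theta_1,\theta_2$ and framings $\alpha_1,\alpha_2$. Suppose that $\beta_1$ meets $\beta_2$ only at the terminal point $q$ of $\beta_1$, and that $q$ is interior to $\beta_2$. Continue $\alpha_1$ across $q$ along $\beta_2$, and define the height difference $H=\chi(\alpha_1-\theta_1)-\chi(\alpha_2-\theta_2)$. If $\beta_1$ arrives on the right of $\beta_2$, then $H\in(-\pi\chi,2\lambda-\pi\chi)$. If it arrives on the left, the same holds for $-H$. In particular, $|H|<2\lambda$.

Flow lines whose angles differ by a multiple of $\pi$ do not cross. If the multiple is odd, they share no arc. If it is even and they share an arc, they coincide from then on.

\item\label{F3} Lift $\xi_z^\theta$ by $\zeta=\log(\cdot-z)$, and transport its framing using $\log\zeta'=-\zeta$. For exactly one lift, $\alpha(s,t)\in(-\pi/2,\pi/2)$ when $s$ is close to the starting time. Call this lift $\hat\xi^\theta_z$. Then $\hat\xi_z^\pi$ lies in the closed region between $\hat\xi_z^0$ and $\hat\xi_z^0+2\pi i$.

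\item\label{F4} Each interior point of an arc is interior to a sub-arc that is part of a flow line started, and staying until then, arbitrarily close to that point. For each disc, angle and $\epsilon>0$, there is a random integer $N$ with finite moments of all orders, such that among any $N$ arcs of that angle in the disc with diameter at least $\epsilon$, two share an arc.
\end{enumerate}

Property~\ref{F3} says that the angle gap on each side of the pair $(\xi_z^0,\xi_z^\pi)$ is $\pi$. Property~\ref{F4} follows from the space-filling $\SLE_{16/\kappa}$ curve whose left boundaries are the flow lines of angle $\theta$. Indeed, flow lines started in one segment of this curve merge before leaving that segment. The curve is continuous, which gives the first claim. For the second, cut the curve into segments of diameter about $\epsilon/10$. By~\cite[Section~3]{GHM}, the segments meeting the disc contain disjoint balls of a random radius whose inverse has finite moments of all orders.

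On small discs, every field in this paper is absolutely continuous with respect to the whole-plane GFF, modulo $2\pi\chi$, with a density in $L^p$ for some $p>1$. So flow lines are defined in small discs and satisfy~\ref{F1}--\ref{F4} there. A \emph{flow line} of such a field is a path that, near each time, is an arc of one of these local flow lines. By~\ref{F4} and~\ref{F2}, it can be continued uniquely, and the collection of arcs does not depend on the dense set of starting points.

A \emph{closed flow line} is a non-contractible simple loop in $X$ whose lift to $\C$ is a flow line. If its angle is $\theta$ and its direction is $\phi\in\pi\Z$, its \emph{level} is
\[
u=\chi(\phi-\theta).
\]
Replacing $\theta$ by $\theta+2\pi$ adds $2\pi$ to the framing, so $u$ is well defined. The set $\LL_+$ consists of the leftward closed flow lines of level $0$, which have angle $\pi$. The set $\LL_-$ consists of the rightward ones, which have angle $0$.

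\subsection{Closed flow lines}

In this subsection $h$ is as in Proposition~\ref{prop::count}, and flow lines are drawn in $\C$. Fix an integer $k\ge1$ with $kv\in2\pi\chi\Z$. Translations by $\Z+k\tau\Z$ then preserve the set of flow lines of each angle.

\begin{lemma}\label{lem::simple}
The lift $\hat\xi_z^\theta$ is simple for all times.
\end{lemma}
\begin{proof}
By~\ref{F1}, the lift is simple near its start and near each time. Suppose that it first meets itself at time $t$, at the point visited at time $s<t$. The part between $s$ and $t$ is a Jordan curve, say clockwise. The earlier part comes from $\Re\zeta=-\infty$, so it lies outside this curve, that is, on its left. Hence the arc ending at time $t$ arrives on the right of the arc through time $s$. By the Umlaufsatz, the height difference is $-2\pi\chi$. This contradicts~\ref{F2}. The counterclockwise case is symmetric.
\end{proof}

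\begin{lemma}\label{lem::close}
Each flow line $\xi=\xi_z^\theta$ eventually runs along a closed flow line. If this loop has direction $\phi$, then $\Im\hat\xi_z^\theta(t)\to\phi$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Cover a fundamental domain of $\Z+k\tau\Z$ by finitely many small discs. The path $\xi$ contains infinitely many successive arcs of a fixed small diameter, and each can be translated into one of these discs. By~\ref{F4}, two of the translates share an arc. So, after a time change, $\xi(t+T)=\xi(t)+\omega$ for large $t$, with $\omega=m+nk\tau$ and $m,n\in\Z$. The field increases by $nkv$ under translation by $\omega$. Hence the framing increases by $nkv/\chi$ over one period.

Suppose that $\omega=0$. The lift is simple by Lemma~\ref{lem::simple}, so over one period it is translated by $2\pi ij$ with $j\ne0$. Its framing is then periodic. The framing of $\xi$ is obtained from it by adding $\Im\zeta$, so it increases by $2\pi j$. This contradicts $n=0$.

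Thus $\omega\neq0$. The tail of $\xi$ lies in a half-plane not containing $z$, so it is simple by Lemma~\ref{lem::simple}. Its framing is therefore periodic, which forces $n=0$. Let $\gamma$ be the two-sided periodic extension of the tail. The flow lines $\gamma$ and $\gamma+1$ have the same angle and do not cross, so one is weakly above the other. Since $\gamma+m=\gamma$ with $m\ne0$, they are equal. So $\gamma$ is the lift of a closed flow line.

Along $\hat\xi_z^\theta$, the real part goes from $-\infty$ to $+\infty$, and the imaginary part converges. A chord from a very early point to a very late point has positive real part. By the normalization in~\ref{F3}, it follows that the framing of the lift satisfies $\alpha(s,t)\to0$ as $t\to\infty$. Adding $\Im\zeta$ gives the last claim.
\end{proof}

Let $\mathcal C$ be the set of closed flow lines of angle $0$ or $\pi$. By~\ref{F2}, they are totally ordered from bottom to top, and distinct ones share no arc. By~\ref{F4}, the number of them modulo $k\tau$ is finite and has finite expectation. It is non-zero by Lemma~\ref{lem::close}. So $\mathcal C$ is a sequence indexed by $\Z$. Give a loop of level $u$ the \emph{label} $u-\pi\chi/2$ on its left side and the label $u+\pi\chi/2$ on its right side.

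\begin{lemma}\label{lem::labels}
Two consecutive loops of $\mathcal C$ carry the same label on the sides that face each other.
\end{lemma}
\begin{proof}
Take a starting point $z$ strictly between the two loops. The flow lines $\xi_z^0$ and $\xi_z^\pi$ cannot cross these loops, and they end on loops $\gamma^0,\gamma^\pi\in\mathcal C$ of different angles. So $\gamma^0$ and $\gamma^\pi$ are the two given loops. Let $\phi^0,\phi^\pi$ be their directions. Their levels are $u^0=\chi\phi^0$ and $u^\pi=\chi(\phi^\pi-\pi)$.

The order in~\ref{F3} holds near $z$, and it persists because the flow lines do not cross. By Lemma~\ref{lem::close}, we get $\phi^0\le\phi^\pi\le\phi^0+2\pi$. There are three cases.
\begin{itemize}
\item If $\phi^\pi=\phi^0$, the loops run the same way and $\gamma^\pi$ is on the left of $\gamma^0$. The facing labels are $u^0-\pi\chi/2$ and $u^\pi+\pi\chi/2$, and $u^\pi=u^0-\pi\chi$.
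\item If $\phi^\pi=\phi^0+2\pi$, the loops run the same way and $\gamma^\pi$ is on the right of $\gamma^0$. The facing labels are $u^0+\pi\chi/2$ and $u^\pi-\pi\chi/2$, and $u^\pi=u^0+\pi\chi$.
\item If $\phi^\pi=\phi^0+\pi$, the loops run opposite ways and $u^\pi=u^0$. The facing sides are both left sides or both right sides.
\end{itemize}
In each case the labels agree.
\end{proof}

\begin{lemma}\label{lem::translates}
A closed flow line $\gamma$ is disjoint from $\gamma+n\tau$ for every $n\ge1$.
\end{lemma}
\begin{proof}
If $\gamma$ has angle $\theta$, then $\gamma'=\gamma+n\tau$, with the translated framing, is a flow line of angle $\theta-nv/\chi$ and the same direction. Suppose that the two meet. Let $p$ be a highest point of $\gamma'$; it is higher than all of $\gamma$. Let $q$ be the first point of $\gamma'$ after $p$ that lies on $\gamma$.

Consider two simple paths that come down the vertical half-line from $+i\infty$ to $p$. The first then follows $\gamma'$ forever. The second follows $\gamma'$ up to $q$, and $\gamma$ afterwards. Give both the framing that equals $-\pi/2$ on the half-line. Chords issued from a point of the half-line point downwards, so their argument stays in $(-\pi,0)$. Hence the two tails have the same direction: $0$ if the loops run rightwards, and $-\pi$ otherwise.

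The framings of the two paths agree up to $q$. It follows that the framing of $\gamma'$, continued across $q$ along $\gamma$, is the framing of $\gamma$. The height difference at $q$ is therefore $nv\ge2\lambda$, which contradicts~\ref{F2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop::count}}

By Lemma~\ref{lem::labels}, the labels read from bottom to top form a walk on $\pi\chi(\Z+\frac12)$ with steps $\pm\pi\chi$, one step for each loop of $\mathcal C$. A leftward loop has its left side below it, so it is an up-step. A rightward loop is a down-step. Translation by $k\tau$ adds $kv>0$ to all labels, so the walk goes from $-\infty$ to $+\infty$. The loops of level $0$ are the steps between $-\pi\chi/2$ and $\pi\chi/2$. Hence $\#\LL_+-\#\LL_-=1$.

Among the translates of a loop by $k\tau\Z$, at most one has level $0$. This gives $\E[\#\LL_\pm]<\infty$. The last assertion is Lemma~\ref{lem::translates}.\qed

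\section{SLE loop on the torus: the intensity}\label{sec::intensity}

We keep the notation of Section~\ref{sec::count}. The aim is now to express the expected number of closed flow lines through $\nu_\tau$. For $j\ge0$, set
\[
F(j)=\int\left(\frac{d(M)}{d_\tau}\right)^{-(1-c)/2}e^{-j^2/(4\pi M)}\,\ud\nu_\tau\ \in[0,\infty].
\]

\begin{proposition}\label{prop::intensity}
There is $K\in(0,\infty)$, depending only on $\kappa$ and on the normalization of the loop measure, such that in the setting of Proposition~\ref{prop::count},
\[
v\,\E[\#\LL_\pm]=K\,e^{v^2/(4\pi y)}\,F(v\mp2\lambda').
\]
\end{proposition}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm::main}]
By Propositions~\ref{prop::count} and~\ref{prop::intensity}, for a dense set of $v\ge2\lambda$, the number $F(v-2\lambda')$ is finite and
\begin{equation}\label{eqn::difference}
K\big(F(v-2\lambda')-F(v+2\lambda')\big)=v\,e^{-v^2/(4\pi y)} .
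\end{equation}
Since $F$ is decreasing, it is finite on $(2\lambda-2\lambda',\infty)$. By dominated convergence, it is continuous there and tends to $0$ at infinity. So~\eqref{eqn::difference} holds for all $v>2\lambda$.

Let $p_j(t)=(2\pi)^{-1}t^{-1/2}e^{-j^2/(4\pi t)}$, and write $r=\sqrt{s/\pi}$, where $s$ is the Laplace variable. For $j>0$, the Laplace transforms of $p_j(t)$, of $(j/t)p_j(t)$ and of $\rho_\kappa(t)$ are
\[
\frac{e^{-jr}}{2\pi r},\qquad e^{-jr},\qquad\frac{2\lambda'r}{\sinh(2\lambda'r)} .
\]
Hence, for $v>2\lambda'$,
\[
\int_0^y\rho_\kappa(y-m)\big(p_{v-2\lambda'}(m)-p_{v+2\lambda'}(m)\big)\,\ud m=\frac{2\lambda'}{\pi}\,\frac vy\,p_v(y).
\]
This says that
\[
F_0(j):=\frac{\pi}{2\lambda'K}\int_0^y\frac{y^{3/2}}{m^{1/2}}\,\rho_\kappa(y-m)\,e^{-j^2/(4\pi m)}\,\ud m
\]
also solves~\eqref{eqn::difference}. The difference $F-F_0$ is $4\lambda'$-periodic on a half-line and tends to $0$, so it vanishes there. Both functions are Laplace transforms in the variables $1/M$ and $j^2$. The underlying measures therefore coincide, which is~\eqref{eqn::main} with $C_\kappa=\pi/(2\lambda'K)$. The density is integrable because $c<1$ and $d(m)$ decays faster than any power as $m\to0$.
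\end{proof}

The proof of Proposition~\ref{prop::intensity} has three steps. Section~\ref{subsec::markov} describes the field given a closed flow line in an annulus. Section~\ref{subsec::change} compares different surfaces. Section~\ref{subsec::identify} identifies the resulting measure. The corollaries are proved in Section~\ref{subsec::cor}.

\subsection{Markov property}\label{subsec::markov}

An \emph{annulus} will mean a relatively compact annular domain $A\subset X$ that separates the two ends of $X$. Let $M_A$ be its modulus. Let $w_A$ map $A$ conformally onto $\{0<\Im w<M_A\}/\Z$, with $w_A(z+1)=w_A(z)+1$ on the lift. The function $\log\frac{w_A(z)-w_A(z')}{z-z'}$ has a unique continuous branch that vanishes for $z'=z+1$. Its value on the diagonal defines $\log w_A'$. With this branch, $w_A$ preserves the direction of every framed non-contractible loop.

The \emph{standard field in $A$ with data $(b_0,b_1)$} is the zero-boundary GFF plus the harmonic function
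\begin{equation}\label{eqn::mean}
b_0+(b_1-b_0)\frac{\Im w_A}{M_A}-\chi\arg w_A' .
\end{equation}
For $\sigma\in\{+,-\}$, let $\mu^\sigma_A=\E\big[\sum_{\gamma\in\LL_\sigma}\delta_\gamma\big]$ be the intensity of its closed flow lines. By~\ref{F4}, this measure is finite on loops that stay in a compact subset of $A$. By~\ref{F1}, for fixed data, it is invariant under conformal maps that preserve top and bottom.

A loop $\gamma$ cuts $A$ into a lower annulus $A_-$ and an upper annulus $A_+$. Let $h^\gamma$ consist of independent standard fields in $A_-$ and $A_+$, with data $(b_0,-\sigma\lambda')$ and $(\sigma\lambda',b_1)$.

\begin{lemma}\label{lem::markov}
Let $h$ be a standard field in a smooth annulus $A$. For every measurable $\Phi\ge0$,
\[
\E\Big[\sum_{\gamma\in\LL_\sigma}\Phi\big(\gamma,h|_{A\setminus\gamma}\big)\Big]=\int\E\big[\Phi(\gamma,h^\gamma)\big]\,\mu_A^\sigma(\ud\gamma).
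\]
\end{lemma}
\begin{proof}
It is enough to consider loops in a fixed annulus $U$ compactly contained in $A$. They are finitely many and totally ordered. Let $\gamma_j$ be the $j$-th one from the bottom, and let $B_j$ be the closed part of $\overline A$ below $\gamma_j$. Put $B_j=\overline A$ if there are fewer than $j$ loops.

The set $B_j$ avoids a given closed set if and only if there are at least $j$ loops whose lower parts avoid it. By~\ref{F1}, this event is determined by the field off that closed set. So $B_j$ is a local set~\cite[Lemma~3.9]{SS}. Given $B_j$ and the field on it, the field in $A_+$ is a zero-boundary GFF plus a harmonic function $f$.

We identify $f$. When the complements of two nested local sets coincide near one side of a boundary arc, their harmonic functions have the same boundary values on that side; see~\cite[Lemma~3.11]{SS} and~\cite[Proposition~3.8]{MS1}. By~\ref{F4}, each point of $\gamma_j$ is interior to an arc of one of countably many stopped flow lines. Compare $B_j$ and this flow line with their union. We find that $f$ has flow line boundary values along all of $\gamma_j$.

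The level of $\gamma_j$ is $0$, and its upper side is its right side exactly when $\sigma=+$. So $f+\chi\arg w'_{A_+}$ tends to $\sigma\lambda'$ on $\gamma_j$. It tends to $b_1$ on the top boundary. Thus $f$ is given by~\eqref{eqn::mean} with data $(\sigma\lambda',b_1)$.

Summing over $j$, we see that, under the measure on the left side of the lemma, the upper field is standard given $\gamma$ and the lower field. Counting from the top instead, the lower field is standard given $\gamma$. These two statements determine the joint law.
\end{proof}

\subsection{Change of surface}\label{subsec::change}

Let $\Sigma$ be either a smooth annulus with a standard field, or the torus with the field~\eqref{eqn::field}. In the second case we integrate $a$ against Lebesgue measure on $\R$. We then let $\mu_\Sigma^\sigma$ be the intensity of $\LL_\sigma$, restricted to the loops of $X$ that project to simple loops. It is invariant under translation by $\tau$, because this translation amounts to a shift of $a$. So we view it as a measure on loops in $\T_\tau$, by keeping one lift of each loop. The cut torus is the annulus between $\gamma$ and $\gamma+\tau$, and we give it the data $(\sigma\lambda',v-\sigma\lambda')$.

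For an annulus $B$ with data $(b_0,b_1)$, and for the torus, define
\[
Y(B)=d(M_B)^{-(1-c)/2}\,e^{-(b_1-b_0)^2/(4\pi M_B)},\qquad Y(\T_\tau)=d_\tau^{-(1-c)/2}\,e^{-v^2/(4\pi y)} .
\]
Let $Y(\Sigma\setminus\gamma)$ be the product of $Y$ over the components of $\Sigma\setminus\gamma$, and set
\begin{equation}\label{eqn::defnu}
\tilde\nu_\Sigma^\sigma(\ud\gamma)=\frac{Y(\Sigma)}{Y(\Sigma\setminus\gamma)}\,\mu_\Sigma^\sigma(\ud\gamma).
\end{equation}

\begin{lemma}\label{lem::change}
Let $A$ be a smooth annulus with arbitrary data, either equal to $\Sigma$ or compactly contained in it. On non-contractible loops in $A$,
\[
\tilde\nu_\Sigma^\sigma(\ud\gamma)=k_\Sigma\exp\Big(-\frac c2\Lambda_\Sigma(\gamma,\Sigma\setminus A)\Big)\,\tilde\nu_A^\sigma(\ud\gamma).
\]
Here $k_\Sigma=1$ if $\Sigma$ is an annulus, and $k_\Sigma$ is a positive constant independent of $\tau$ and $v$ if $\Sigma$ is a torus. In particular, $\tilde\nu_\Sigma^\sigma$ does not depend on the data.
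\end{lemma}
\begin{proof}
Fix a smooth annulus $U$ compactly contained in $A$, and consider loops in $U$. Given the trace $\psi$ of the field on $\partial U$, the field inside $U$ has the same law for $A$ and for $\Sigma$. So the law for $\Sigma$, restricted to $U$, has a density $R(\psi)$ with respect to the law for $A$. Closed flow lines in $U$ are determined by the field in $U$. By Lemma~\ref{lem::markov},
\[
\mu_\Sigma^\sigma(\ud\gamma)=\E\big[R(h^\gamma|_{\partial U})\big]\,\mu_A^\sigma(\ud\gamma),
\]
where $h^\gamma$ is the field in $A\setminus\gamma$. We must show that, for each fixed simple loop $\gamma$,
\begin{equation}\label{eqn::goal}
\E\big[R(h^\gamma|_{\partial U})\big]=k_\Sigma\,e^{-\frac c2\Lambda_\Sigma(\gamma,\Sigma\setminus A)}\,\frac{Y(\Sigma\setminus\gamma)\,Y(A)}{Y(\Sigma)\,Y(A\setminus\gamma)} .
\end{equation}

The left side is a Gaussian integral. It depends on $\gamma$ only through the mean and covariance of $h^\gamma$ near $\partial U$. These vary continuously, up to smooth kernels, when $\gamma$ varies uniformly among simple loops, by Carath\'eodory's theorem. The right side is also continuous in $\gamma$. So we may assume that $\gamma$ is smooth.

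\emph{Step 1: Gaussian integration.} Let $S$ be one of $A$, $\Sigma$, $A\setminus\gamma$, $\Sigma\setminus\gamma$. Consider the function that is harmonic in $S\setminus\partial U$, equals $\psi$ on $\partial U$, and has the boundary values and monodromy prescribed for $S$. Let $\LE_S(\psi)$ be its Dirichlet energy. The quadratic part of $\LE_S$ is the Neumann jump operator $N_S$ on $\partial U$. The trace $\psi$ has formal density
\[
\frac{1}{\LN_S}\,e^{-\LE_S(\psi)/(4\pi)},\qquad\LN_S=(\det\nolimits_\zeta N_S)^{-1/2}\,e^{-\min\LE_S/(4\pi)} .
\]
The four operators $N_S$ differ by smoothing operators, so ratios of their $\zeta$-determinants are Fredholm determinants. Hence the ratios of these formal densities are the true Radon--Nikodym derivatives. For the torus, $N_S$ vanishes on constants. In that case $\det_\zeta N_S$ is to be read as $\det'_\zeta N_S/\mathrm{length}(\partial U)$, times an absolute constant coming from the measure $\ud a$.

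The energies inside $U$ cancel in the differences, so $\LE_\Sigma-\LE_A=\LE_{\Sigma\setminus\gamma}-\LE_{A\setminus\gamma}$. Therefore
\[
\E\big[R(h^\gamma|_{\partial U})\big]=\frac{\LN_{\Sigma\setminus\gamma}\,\LN_A}{\LN_\Sigma\,\LN_{A\setminus\gamma}} .
\]
Write $\det(S)$ for the $\zeta$-determinant of the Dirichlet Laplacian, and $\det(\T_\tau)=d_\tau$. The gluing formula of~\cite{BFK} states that $\det(S)$ equals $\det(S\setminus\partial U)\det_\zeta N_S$, up to a factor that is local to $\partial U$. It holds on the torus with the conventions above. The factors $\det(S\setminus\partial U)$ cancel in our ratio. So, up to the absolute constant, we may replace $\LN_S$ by
\[
Z(S)=\det(S)^{-1/2}\,e^{-\min\LE_S/(4\pi)} .
\]

\emph{Step 2: the conformal anomaly.} Let $B$ be a smooth annulus with data $(b_0,b_1)$, and put $I=\int_B|\nabla\log|w_B'||^2$. The minimal energy is that of~\eqref{eqn::mean}. The function $\arg w_B'$ has a single-valued harmonic conjugate, so it has zero flux through the annulus and is orthogonal to $\Im w_B$ for the Dirichlet form. The minimal energy is thus $(b_1-b_0)^2/M_B+\chi^2I$.

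The straight cylinder is flat with geodesic boundary, and $\log|w_B'|$ is harmonic. So the Polyakov--Alvarez formula~\cite{OPS} reduces to $\det(B)=d(M_B)\,e^{-I/(12\pi)}$. Eliminating $I$ and using $c=1-6\chi^2$, we get
\[
Z(B)=\det(B)^{-c/2}\,Y(B).
\]
The same identity holds for the torus, where the minimal energy is $v^2/y$.

Finally, comparing heat traces as in~\cite[Section~2]{Dub} gives
\[
e^{\Lambda_\Sigma(\gamma,\Sigma\setminus A)}=\frac{\det(\Sigma\setminus\gamma)\,\det(A)}{\det(\Sigma)\,\det(A\setminus\gamma)} .
\]
On the torus, one applies this to the massive Laplacian and lets the mass tend to $0$. This yields the same identity, up to an absolute constant fixed by the speed of Brownian motion. Combining the last two displays with Step~1 proves~\eqref{eqn::goal}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop::intensity}}\label{subsec::identify}

Let $\iota(z)=-z$. If $h$ is a standard field in $A$ with data $(b_0,b_1)$, then $h\circ\iota$ is a standard field in $-A$ with data $(b_1,b_0)$. A flow line $\xi$ of $h$ with angle $\theta$ and framing $\alpha$ gives the flow line $-\xi$ of $h\circ\iota$ with angle $\theta+\pi$ and framing $\alpha+\pi$. So $\iota$ preserves levels and exchanges leftward and rightward loops. Consequently,
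\begin{equation}\label{eqn::flip}
\iota_*\tilde\nu_A^+=\tilde\nu_{-A}^- .
\end{equation}
It follows that $\tilde\nu_A:=\tilde\nu_A^++\tilde\nu_A^-$ is invariant under all conformal maps between smooth annuli, including those that exchange the two boundary components. We use this to define it on smooth planar annuli.

By Lemma~\ref{lem::change}, these measures satisfy~\eqref{eqn::restriction}. Every simple loop in a bounded domain $D$ goes around some smooth annulus compactly contained in $D$. Any two such annuli contain a third one. So~\eqref{eqn::restriction} defines a measure $\tilde\nu_D$ consistently. This family is conformally invariant, and it has the finiteness property of Lemma~\ref{lem::MKS} by~\ref{F4}. It is non-zero: otherwise Lemma~\ref{lem::change} would show that the torus field has no closed flow line projecting to a simple loop, contradicting Proposition~\ref{prop::count}.

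By Lemma~\ref{lem::MKS}, the family $\tilde\nu$ is a positive multiple of the SLE loop measure. By Lemma~\ref{lem::change} and the definition of $\nu_\tau$, there is therefore a constant $K>0$, independent of $\tau$ and $v$, such that
\[
\tilde\nu^+_{\T_\tau}+\tilde\nu^-_{\T_\tau}=2K\nu_\tau .
\]
The map $\iota$ preserves the torus and the modulus. By~\eqref{eqn::flip}, it exchanges the two measures on the left. So the law of $M$ under each of them is $K$ times its law under $\nu_\tau$.

Translating a loop by $\tau$ amounts to shifting $a$ by $v$. Hence counting all loops of $X$ with $a\in[0,v)$ is the same as counting one lift of each loop with $a\in\R$. By Proposition~\ref{prop::count}, all the loops in $\LL_\sigma$ project to simple loops. So $v\,\E[\#\LL_\sigma]$ is the total mass of $\mu^\sigma_{\T_\tau}$. By~\eqref{eqn::defnu}, this mass is
\[
K\int\left(\frac{d(M)}{d_\tau}\right)^{-(1-c)/2}\exp\Big(\frac{v^2}{4\pi y}-\frac{(v-2\sigma\lambda')^2}{4\pi M}\Big)\,\ud\nu_\tau ,
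\]
which is the claim.\qed

\subsection{Proof of the corollaries}\label{subsec::cor}

\begin{proof}[Proof of Corollary~\ref{cor::sewing}]
By Theorem~\ref{thm::main}, we have $F=F_0$ on $(0,\infty)$, so~\eqref{eqn::difference} holds for all $v>2\lambda'$. Note that $(2\lambda)^2=\pi^2g$ and $\lambda'/\lambda=1/g$. Pair the terms $k$ and $-k$ in $Z_n^{\mathrm{ann}}$. The left side of~\eqref{eqn::sewing} becomes
\[
\frac1{\sqrt{d_\tau}}\sum_{k\ge1}U_{k-1}\Big(\frac n2\Big)\big(F(2\lambda k-2\lambda')-F(2\lambda k+2\lambda')\big)
=\frac{2\lambda}{K\sqrt{d_\tau}}\sum_{k\ge1}k\,U_{k-1}\Big(\frac n2\Big)e^{-\frac{\pi gk^2}{4y}} .
\]
The exchange of sum and integral is justified by the Gaussian decay of $F$. Since $\partial_n\,2T_k(n/2)=k\,U_{k-1}(n/2)$, this proves~\eqref{eqn::sewing}.

Now take $\kappa=8/3$ and $n=0$, so that $c=0$, $g=3/2$ and $U_{k-1}(0)=\sin(k\pi/2)$. Euler's pentagonal theorem gives
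\[
\sum_{k\in\Z}\sin(k\pi/2)\,e^{-\pi(3k-2)^2/(24M)}=\eta\big(i/(2M)\big),
\]
that is, $Z_0^{\mathrm{ann}}=1$. By Jacobi's identity, $\partial_nZ_n^{\mathrm{tor}}|_{n=0}=d_\tau^{-1/2}\,\eta\big(3i/(2y)\big)^3$. The relation $\eta(i/t)=\sqrt t\,\eta(it)$ turns this into a multiple of~\eqref{eqn::saw}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor::lerw}]
We identify the limit of the cycle, in the manner of~\cite{BD}. Consider the uniform spanning forest whose components are rooted at non-contractible cycles or at the wired boundary. On a torus, and in a smooth annulus, its cycles converge in law to finitely many disjoint simple loops in the interior, and the limit is conformally invariant~\cite{KK,BLR}. The event that there is exactly one cycle, in the given class, has positive limiting probability. So the cycle of the corollary converges to a simple loop.

For a smooth annulus $A$, let $\nu^\delta_A(\gamma)$ be the number of wired forests whose only cycle is $\gamma$, divided by the number of those with no cycle. These measures converge to a finite, non-zero, conformally invariant family. Let $\mu^\delta$ be the random walk loop measure. By the matrix-tree theorem,
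\[
\nu^\delta_A(\gamma)=4^{-|\gamma|}\exp\big(\mu^\delta[\text{loops in }A\text{ that meet }\gamma]\big).
\]
The mass of the random walk loops that meet two sets at positive distance converges to its Brownian counterpart, by the coupling of~\cite{LT} and the Beurling estimate. So the limiting family satisfies~\eqref{eqn::restriction} with $c=-2$. It extends to all domains as in Section~\ref{subsec::identify}, and by Lemma~\ref{lem::MKS} it is the $\SLE_2$ loop measure.

On the torus, the matrix-tree theorem shows that a cycle $\gamma\subset A$ has probability proportional to
\[
\nu^\delta_A(\gamma)\exp\big(\mu^\delta[\text{meet }\gamma\text{ and the complement of }A]-\mu^\delta[\text{meet }B_1\text{ and }B_2]\big).
\]
Here $B_1,B_2$ are two fixed disjoint discs, loops counted in both terms are cancelled, and the constant of proportionality does not depend on $A$. Long loops that avoid one of the four sets have exponentially small mass, uniformly in $\delta$. So the exponent converges to $\Lambda_{\T_\tau}(\gamma,\T_\tau\setminus A)$ plus a constant. The limiting law is thus proportional to $\nu_\tau$. The modulus is a continuous function of a simple loop, and~\eqref{eqn::main} with $c=-2$ gives the stated density.
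\end{proof}

We close with two comparisons with known formulas, and with the limits of the result.

First, let $y\to\infty$ in~\eqref{eqn::main}. Since $\eta(2im)\sim e^{-\pi m/6}$, the normalized law of $y-M$ converges to the density proportional to $e^{\pi\chi^2t}\rho_\kappa(t)$. By~\eqref{eqn::rho}, the limit of $2\pi(y-M)$ has moment generating function proportional to
\[
x\ \longmapsto\ \frac{\sqrt{(1-\kappa/4)^2+\kappa x/2}}{\sin\big(\pi\sqrt{(1-\kappa/4)^2+\kappa x/2}\,\big)} .
\]
This agrees with the law of the electrical thickness on the sphere found in~\cite{ACSW}.

Second, take $\kappa=2$ and $n=-2$ in~\eqref{eqn::sewing}. Jacobi's identity gives $Z_{-2}^{\mathrm{ann}}(M)=d(M)$. So the total mass of $\nu_\tau$ is a constant times
\[
d_\tau^{-3/2}\sum_{k\ge1}(-1)^{k+1}k^2e^{-\pi k^2/(2y)} .
\]
This agrees with the one-cycle term in the expansion of the twisted Laplacian determinant, which is the quantity studied in~\cite{Ken}.

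The case $\kappa=4$ is not covered, because we use flow lines started at interior points. Corollary~\ref{cor::sewing} concerns the continuum loop measure. It does not address the part of the torus partition function without non-contractible loops, nor the convergence of lattice loop models for $\kappa\neq2$.

\end{document}
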